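\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{MainThm}{Theorem}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\spinc}{\mathrm{spin}^c}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\HH}{\mathit{HH}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\tB}{\widetilde{\mathcal{B}}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\epsilon}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^2}
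\newcommand{\Lotimes}{\otimes^{L}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}

\begin{document}
\title[Bordered Monopole Floer Homology]{Bordered Monopole Floer Homology and the Categorification of Donaldson's TQFT}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that monopole Floer homology with mod $2$ coefficients can be computed by cutting a $3$-manifold along closed surfaces of any genus. For each positive degree of the $\spinc$ structure, we assign a smooth and proper dg algebra to a surface and a perfect bimodule to a cobordism. Composition of cobordisms becomes tensor product, and the Floer homology of a closed-up cobordism is Hochschild cohomology. This lifts Donaldson's $2+1$ dimensional TQFT for the Seiberg-Witten invariants to a $2+1+1$ dimensional theory. We deduce a pairing theorem along separating surfaces, valid for all $\spinc$ structures and modulo any power of $U$.
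\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Donaldson \cite{Don} proposed that the Seiberg-Witten invariants of $3$-manifolds with $b_1>0$ come from a $2+1$ dimensional field theory, in which a surface is assigned the homology of a vortex moduli space. Nguyen \cite{Ng} turned this proposal into a theorem. He showed that the monopoles on a cobordism $W$ form an immersed Lagrangian correspondence $L$ between vortex moduli spaces. When the ends of $W$ are glued by a diffeomorphism $h$ to give a closed manifold $Y$, he proved that
\begin{equation}\label{eq:Ng}
 \sum_{\s|_W=\s_0} SW(Y,\s)=[L]\cap[\Gamma_h],
\end{equation}
where $\Gamma_h$ is the graph of the map induced by $h$.

For non-torsion $\spinc$ structures, the left side of (\ref{eq:Ng}) is the Euler characteristic of a monopole Floer group. One would like the Floer groups themselves, together with their four-dimensional cobordism maps, to obey such a rule. A surface should then be assigned a category of finite type, a cobordism should be assigned a functor, and the intersection number should become a space of morphisms. In this paper we construct a theory of this kind.

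We work over $\F=\Z/2$, and all complexes, dg algebras and dg categories are ungraded. Surfaces are closed, connected and oriented. A \emph{cobordism} $W:\Sigma\to\Sigma'$ is a compact connected oriented $3$-manifold whose boundary is identified with $-\Sigma\sqcup\Sigma'$. We write $WW'$ for $W$ followed by $W'$, and $I=I_\Sigma$ for $[0,1]\times\Sigma$. Fix an integer $d\geq1$. If a closed $3$-manifold $Y$ contains a given surface $\Sigma$, we put
$$\HM(Y;d)=\bigoplus_{\langle c_1(\s),\Sigma\rangle=2d}\HM(Y,\s).$$
This group vanishes unless the genus of $\Sigma$ exceeds $d$. Recall that a dg module is \emph{perfect} if, in the derived category, it is a summand of a finite iterated cone of free modules of rank one. A dg algebra is \emph{proper} if its homology is finite dimensional, and \emph{smooth} if it is perfect as a bimodule over itself.

\begin{MainThm}\label{ThmOne}
There are dg algebras $A(\Sigma)$, one for each surface of genus greater than $d$, and perfect $A(\Sigma)$-$A(\Sigma')$ bimodules $M(W)$, one for each cobordism $W:\Sigma\to\Sigma'$ between such surfaces, with the following properties.
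\begin{enumerate}
\item[(i)] $A(\Sigma)$ is smooth and proper, and $M(I_\Sigma)\simeq A(\Sigma)$.
\item[(ii)] For $W:\Sigma\to\Sigma'$ and $W':\Sigma'\to\Sigma''$,
$$M(WW')\simeq M(W)\Lotimes_{A(\Sigma')}M(W').$$
\item[(iii)] For $W_0,W_1:\Sigma\to\Sigma'$,
\begin{equation}\label{eq:Ext}
\HM(-W_0\cup W_1;d)\cong\Ext\big(M(W_0),M(W_1)\big),
\end{equation}
where $\Ext$ denotes morphisms in the derived category of bimodules. In particular, if $Y$ is obtained by identifying the two ends of $W:\Sigma\to\Sigma$, then
\begin{equation}\label{eq:trace}
\HM(Y;d)\cong\HH^*\big(A(\Sigma),M(W)\big).
\end{equation}
\item[(iv)] By (\ref{eq:Ext}), the relative invariant of a four-dimensional cobordism with corners from $W_0$ to $W_1$ is a morphism $M(W_0)\to M(W_1)$. Stacking such cobordisms corresponds to composing morphisms, and placing them side by side corresponds to the tensor product.
\end{enumerate}
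\end{MainThm}

When $W_0$ is the mapping cylinder of $h$, formula (\ref{eq:Ext}) is the Floer-theoretic form of (\ref{eq:Ng}). Corollary \ref{CorSpinc} gives the refinement in which $\s_0$ is prescribed. If $\Sigma$ has genus $g$ and $k=g-1-d$, then (\ref{eq:trace}) and the known calculation for $S^1\times\Sigma$ (\cite[Theorem 9.3]{OS3} with \cite{KLT}; see also \cite{MW}) give an isomorphism of vector spaces
$$\HH^*(A(\Sigma))\cong H_*(\Sym^k\Sigma;\F).$$
The right side is the space that Donaldson assigns to $\Sigma$. The algebra $A(\Sigma)$ itself is the endomorphism algebra of finitely many compression bodies with $k$ one-handles, which play the part of product tori in $\Sym^k\Sigma$.

A surface on which $c_1(\s)$ is nonzero cannot separate. Nevertheless, the case $d=1$ of Theorem \ref{ThmOne} implies a gluing theorem for separating surfaces and arbitrary $\spinc$ structures. Let $\HM^{(n)}(Y,\s)$ be the homology of the cone of $U^n$ on the complex defining $\widehat{\HM}_\bullet(Y,\s)$. As a vector space it is $\ker U^n\oplus\coker U^n$. For $n=1$ it is isomorphic to $\widehat{\HF}(Y,\s)$, and its dimensions for all $n$ determine the $\F[[U]]$-module $\widehat{\HM}_\bullet(Y,\s)$.

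\begin{MainThm}\label{ThmTwo}
Let $\Sigma$ be a surface of any genus and let $n\geq1$. There are a smooth and proper dg algebra $A_n(\Sigma)$, an autoequivalence $\Theta$ of its derived category, and a perfect module $M_n(Y,\s)$ for every compact connected oriented $\spinc$ $3$-manifold $(Y,\s)$ with boundary $\Sigma$, such that
$$\bigoplus_{\s|_{Y_0}=\s_0,\ \s|_{Y_1}=\s_1}\HM^{(n)}(-Y_0\cup_\Sigma Y_1,\s)\cong\Ext_{A_n(\Sigma)}\big(M_n(Y_0,\s_0),\Theta M_n(Y_1,\s_1)\big).$$
\end{MainThm}

Let us compare these results with earlier work. The case $g=d+1$ of Theorem \ref{ThmOne}, where the vortex moduli space is a point, amounts to the excision theorem of Kronheimer and Mrowka \cite{KM2}, which we use. Wang \cite{Wa} proved a gluing theorem along tori, and Nguyen \cite{Ng2} developed analysis for a Floer theory with Lagrangian boundary conditions. The closest precedent is unpublished work of Baldwin and Bloom \cite{BB}, directed at a pairing theorem for manifolds with connected boundary. The idea of forming a category whose objects are bordered $3$-manifolds and whose morphisms are monopole Floer complexes is theirs. So is the idea of generating it by surgery triangles; see \cite{Cu,Ni} for their finite generation theorem. Statements (i) and (iii) require something further, namely that the identity cobordism be generated by cobordisms whose two ends are decoupled. This is our Proposition \ref{PropDiagonal}.

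In Heegaard Floer theory, Lipshitz, Ozsv\'ath and Thurston \cite{LOT1,LOT2} proved pairing theorems of the above shape in every genus, and Auroux \cite{Aur} identified their algebras in terms of symmetric products. There the surface is punctured and $U=0$. Versions that retain $U$ have been constructed for torus boundary \cite{LOT3,Ze}. A symplectic field theory based on the symmetric products of closed surfaces is the aim of a program of Perutz and Lekili \cite{Per,Lek}, surveyed in \cite{Weh}. We know of no earlier proof of Theorem \ref{ThmOne} for $g>d+1$. We do not identify $A(\Sigma)$ with the Fukaya category of $\Sym^k\Sigma$, nor do we give a combinatorial presentation of it, and we leave aside gradings and signs.

The proof has three parts. In Section 3 we assemble the Floer complexes of the closed manifolds $-W_0\cup W_1$ into a dg $2$-category. The $4$-manifolds involved are built from planar diagrams, modeled on the quilts of Wehrheim and Woodward \cite{WW}. Since $d\neq0$ there are no reducibles, and the analysis needed is that of families of metrics, as in \cite{KM,KMOS,Bl}. Related coherent structures appear in \cite{Lin} and, for instantons, in \cite{Ye}.

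In Section 4 we show that a surgery triad is an exact triangle in this category. This is stronger than exactness on homology, because a Massey product has to be computed. We compute it by differentiating the blow-up formula with respect to a local system. Compare Polishchuk's use of families to study triple products on the torus \cite{Pol}.

Section 5 contains the main point. By the triangle, there is a morphism from the identity to a Dehn twist whose cone factors through a surface of smaller genus. If a composite of such morphisms vanishes, then the identity is a summand of an iterated cone of cobordisms which factor in this way. This mechanism is due to Seidel \cite[Corollary 5.8]{Sei}; see also \cite{AS} for resolutions of the diagonal. We obtain the vanishing from the fact that the product of a circle and a surface of genus two fibers over the circle with fibers of every genus $g\geq2$, while its Floer homology is zero in all degrees $0<d<g-1$. Induction lowers the genus to $d+1$, where excision applies. Theorems \ref{ThmOne} and \ref{ThmTwo} are deduced in Sections 6 and 7. Heegaard Floer theory plays no role in the proof of Theorem \ref{ThmOne}.

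\section{The Monopole Floer Groups}

We recall what we need from \cite{KM}. Say that a $\spinc$ structure has \emph{degree $d$} if $c_1$ evaluates to $2d$ on the given surface. Such a structure is not torsion, so for small perturbations all critical points are irreducible. The groups $\widehat{\HM}$ and $\check{\HM}$ then coincide, and we write $\HM$ for both. The complex defining $\HM(Y;d)$ is finite dimensional, and $U$ acts nilpotently on its homology. We use the following five facts.

\medskip\noindent\textbf{(F1) Cobordisms} (\cite[\S\S24--26]{KM}; see \cite[\S2.5]{KM2} for disconnected ends in the absence of reducibles). Let $X$ be a connected cobordism from $Y_1\sqcup\dots\sqcup Y_n$ to $Y$, with $n\geq0$. Suppose each boundary component contains a given surface, and that these surfaces are homologous in $X$. Then $X$ induces a map $\bigotimes_i\HM(Y_i;d)\to\HM(Y;d)$, which is a finite sum over the $\spinc$ structures of degree $d$ on $X$. A product induces the identity. The composite of the maps of two $\spinc$ cobordisms is the sum of the maps of all $\spinc$ structures on the union that restrict to the given ones. For $n=0$ we obtain the relative invariant $[X]\in\HM(Y;d)$.

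\medskip\noindent\textbf{(F2) Adjunction} \cite[Corollary 40.1.2]{KM}. If $\s$ is not torsion and $\HM(Y,\s)\neq0$, then $|\langle c_1(\s),G\rangle|\leq2g(G)-2$ for every surface $G\subset Y$ of positive genus.

\medskip\noindent\textbf{(F3) Excision} \cite[Theorem 3.1 and its proof]{KM2}. Let $Y_1$ and $Y_2$ contain nonseparating copies of a surface $R$ of genus $d+1$. Cut them open to obtain $Y_1'$ and $Y_2'$, and glue these cyclically to form $Y$. Attaching $[0,1]\times(Y_1'\sqcup Y_2')$ to $(\text{octagon})\times R$ along alternate sides gives a cobordism from $Y_1\sqcup Y_2$ to $Y$. It induces an isomorphism $\HM(Y_1;d)\otimes\HM(Y_2;d)\to\HM(Y;d)$.

\medskip\noindent\textbf{(F4) Blowing up} \cite[\S39.3]{KM}. On $([0,1]\times Y)\#\CPbar$, the $\spinc$ structures whose first Chern class evaluates to $2m+1$ on the exceptional sphere induce the map $U^{m(m+1)/2}$ on $\HM(Y;d)$.

\medskip\noindent\textbf{(F5) Adding a handle.} We have $\dim\HM(Y\#(S^1\times S^2);d)\leq2\dim\HM(Y;d)$. This follows from the surgery exact sequence \cite[Theorem 2.4]{KMOS} for an unknot disjoint from the surface, since the maps in that sequence preserve the degree.

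\section{The Category of Cobordisms}

A \emph{marked cobordism} is a cobordism $W$ with a spin structure and a closed oriented $1$-manifold $\gamma_W$ in its interior. We call it \emph{unmarked} if $\gamma_W$ is empty, in which case the spin structure is irrelevant. Markings will be used only in Section 4. We take all manifolds from a fixed set that contains every diffeomorphism type.

A \emph{word} $w:\Sigma\to\Sigma'$ is a nonempty composable sequence of marked cobordisms, and $|w|$ is their union. A \emph{color} is a pair $c=(w,w')$ of words with the same source and the same target. It determines a closed connected $3$-manifold and a $1$-cycle in it,
$$Y_c=-|w|\cup|w'|,\qquad\gamma_c=\gamma_{w'}-\gamma_w.$$
All the surfaces occurring in $w$ and $w'$ are homologous in $Y_c$, so $\HM(Y_c;d)$ is unambiguous.

\subsection{Diagrams}

\begin{Definition}
A \emph{diagram} is a rectangle in the plane from whose interior $n\geq0$ disjoint numbered rectangles have been removed, all with horizontal and vertical sides, together with finitely many disjoint \emph{bands}. Each band runs upward, from the bottom of the outer rectangle or the top of an inner one, to the bottom of an inner rectangle or the top of the outer one. Every horizontal side meets at least one band. The bands are labeled by marked cobordisms and the complementary \emph{regions} by surfaces, so that each band has its source on the left and its target on the right.
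\end{Definition}

Each boundary circle of a diagram has a color $(w,w')$, with $w$ read along the bottom of the rectangle and $w'$ along the top. Round the corners of the rectangles, and identify a collar of each boundary circle with a standard model depending only on its color. Parametrize each band as $J\times[0,1]$, with $J$ an interval running along it. The result is a \emph{seamed surface} $S$. An isomorphism of seamed surfaces is an orientation-preserving diffeomorphism that respects the labels, the numbering and the collars, and has the form $\varphi\times\mathrm{id}$ near each band.

An \emph{operation} with inputs $c_1,\dots,c_n$ and output $c$ is an isomorphism class of seamed surfaces with these inner and outer colors. Inserting a diagram into an inner rectangle of another gives a diagram. The operations therefore form a colored operad $\cO$ in the category of sets. Its identities are annuli whose bands all run from one boundary circle to the other.

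\begin{Lemma}\label{LemmaRigid}
The automorphism group of a seamed surface is weakly contractible. Renumbering the inputs of an operation by a nontrivial permutation changes the operation.
\end{Lemma}

\begin{proof}
Starting at any inner rectangle and following bands upward, one reaches the outer rectangle. The union of the bands and the boundary is thus connected, and so every region is a disk. Consider an isomorphism from $S$ to itself which is allowed to permute the inner circles. If it preserves one circle, it preserves every band meeting that circle, and hence the circle at the other end of the band. It therefore preserves all circles and bands, which proves the second claim. Restriction to the bands now fibers the automorphism group over a product of groups of diffeomorphisms of intervals, which are convex. The fiber is a product of groups of diffeomorphisms of disks fixed near the boundary, and these are contractible \cite{Sm}.
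\end{proof}

A seamed surface determines a connected oriented $4$-manifold
$$X(S)=\bigcup_{\text{regions }P}P\times\Sigma_P\ \cup\bigcup_{\text{bands}}J\times W,$$
in which $J\times\partial W$ is glued to the pieces lying over the two sides of the band. It is a cobordism from $\bigsqcup Y_{c_i}$ to $Y_c$, and all the surfaces $\Sigma_P$ are homologous in it. It contains the $2$-chain $\nu=\sum J\times\gamma_W$, with $\partial\nu=\gamma_c-\sum\gamma_{c_i}$. The construction is functorial for isomorphisms, and takes the gluing of seamed surfaces to the gluing of cobordisms.

We use $\nu$ to introduce local coefficients, as in \cite[\S2.2]{KM2}, over the ring
$$\kk=\F[t]/(t^2-1)=\F[\eps]/(\eps^2),\qquad\eps=1+t.$$
For each color, fix a metric on $Y_c$ and small admissible perturbations. Let $C(c)$ be the free $\kk$-module on the critical points of degree $d$. The spin structures give a square root of the determinant line bundle along $\gamma_c$ and $\nu$. For each critical point $\mathfrak a$ choose a real number $\rho(\mathfrak a)$, zero in the unmarked case, such that this square root has holonomy $e^{2\pi i\rho(\mathfrak a)}$ along $\gamma_c$. A monopole on $X(S)$ with incoming limits $\mathfrak a_i$ and outgoing limit $\mathfrak b$ is counted with weight $t^r$, where
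\begin{equation}\label{eq:weight}
r=\frac{i}{4\pi}\int_\nu F_{A^t}-\rho(\mathfrak b)+\sum_i\rho(\mathfrak a_i).
\end{equation}
Here $A^t$ is the connection on the determinant line. By Stokes' theorem $r$ is an integer. It depends only on the homotopy class of the monopole and is additive under gluing. The same rule on the cylinder defines the differential of $C(c)$. Setting $t=1$ recovers the ordinary complexes and maps.

\subsection{Families of Metrics}

\begin{Proposition}\label{PropStrict}
There are complexes $\tB(c)$ of free $\kk$-modules, and a chain map
$$\tB(c_1)\otimes_\kk\dots\otimes_\kk\tB(c_n)\to\tB(c)$$
for each operation, strictly compatible with composition, identities and renumbering. The homology of $\tB(c)$ is identified with that of $C(c)$, in such a way that the operation represented by $S$ induces the map of $X(S)$. The same holds for $\cB(c)=\tB(c)\otimes_\kk\F$ and $C(c)\otimes_\kk\F$, compatibly with reduction modulo $\eps$.
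\end{Proposition}

\begin{proof}
We first construct the structure up to coherent homotopy, and then make it strict.

\emph{Step 1: the families.} By a tree we mean a rooted tree with numbered leaves whose vertices are labeled by operations. The inputs of each label are matched with the incoming edges, and colors agree along edges. Identities and operations without inputs are allowed as labels. By Lemma \ref{LemmaRigid}, a tree has no automorphisms, even if the numbering is forgotten. Let $E(T)$ be the set of internal edges of $T$. For $e\in E(T)$, let $T/e$ be obtained by contracting $e$ and composing the two labels, and let $T_e'$ and $T_e''$ be obtained by cutting $e$.

For each $T$ we choose a family, parametrized by $\ell\in[0,\infty)^{E(T)}$, of seamed surfaces $S$ representing the composite of all the labels, with metrics and perturbations on $X(S)$. The perturbations are those of \cite[\S24.1 and \S26.1]{KM}. They are supported in product neighborhoods of the boundary and of the necks described below, and all data agree at the boundary with the choices already made. We require the following.
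\begin{enumerate}
\item[(a)] For small $\ell_e$, the family is pulled back from that of $T/e$.
\item[(b)] For large $\ell_e$, it is obtained by joining the families of $T'_e$ and $T''_e$ with a neck $[0,\ell_e]\times Y_c$, where $c$ is the color of $e$.
\item[(c)] The parametrized moduli spaces of formal dimension at most one are regular.
\end{enumerate}

We proceed by induction on $|E(T)|$, making choices that do not depend on the numbering. If $E(T)$ is empty, any regular choice will do. Otherwise (a) and (b) prescribe the family outside a compact subset of the open cube. The prescriptions agree on overlaps, because two edges can be contracted or cut in either order. It remains to fill in a ball. On a collar of its boundary, keep the manifolds and metrics and scale the perturbations near the necks to zero. By Lemma \ref{LemmaRigid}, the bundle of seamed surfaces over the boundary sphere is trivial, so it extends over the ball. The metrics and the remaining perturbations extend because they range over convex sets.

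The moduli spaces over a face of $[0,\infty]^{E(T)}$ are products of moduli spaces of smaller trees. By induction, compactness and the gluing theorem, (c) holds near the boundary of the cube. We achieve it everywhere by changing the perturbation near $\partial X(S)$ over the interior \cite[Proposition 24.4.10]{KM}.

\emph{Step 2: the relations.} Every $\spinc$ structure of degree $d$ on $X(S)$ has degree $d$ on each end and each neck. So all critical points, and all components of broken monopoles, are irreducible, and no gluing is obstructed. For fixed limits, the topological energy and the formal dimension vary by multiples of the same relative $c_1^2$, with opposite signs. Fixing the dimension therefore bounds the energy, uniformly over the $\spinc$ structures. The compactness and gluing theorems of \cite[\S\S24.6, 24.7, 26.1]{KM} thus apply, as they do to the families with several necks in \cite[\S5]{KMOS} and \cite{Bl}.

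The weighted count of isolated points in the parametrized moduli spaces is accordingly finite, and defines a map $m_T:\bigotimes C(c_i)\to C(c)$. An end of a one-dimensional moduli space arises when a trajectory breaks off, when one $\ell_e$ reaches $0$, or when one $\ell_e$ tends to $\infty$. Strata of higher codimension are empty by (c). Hence
\begin{equation}\label{eq:BV}
\partial m_T+m_T\partial=\sum_{e\in E(T)}\big(m_{T/e}+m_{T'_e}\circ_e m_{T''_e}\big).
\end{equation}

\emph{Step 3: rectification.} Consider the spaces of trees with internal edge lengths in $[0,\infty]$, where an edge of length zero is contracted. Grafting along edges of infinite length makes them an operad, once a formal unit is added for each color. This is the construction of Boardman and Vogt \cite{BV}. Let $\cW$ be its operad of cellular chains over $\F$. Equation (\ref{eq:BV}) says exactly that $C$ is a $\cW$-algebra.

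Let $\cO_+$ be the $\F$-span of $\cO$, also with new formal units. Composing labels gives a map of operads $\cW\to\cO_+$. It is a quasi-isomorphism, since shrinking all edges contracts the space of trees with a given composite. In each arity both sides are nonnegatively graded complexes of free modules over the symmetric group, by Lemma \ref{LemmaRigid}, so the map is an equivariant homotopy equivalence. It follows that the free $\cW$-algebra on any collection of complexes maps by a homotopy equivalence to the free $\cO_+$-algebra.

The two-sided bar construction of the free algebra monads \cite[\S9]{May} now gives maps of $\cW$-algebras
$$C\longleftarrow B(\cW,\cW,C)\longrightarrow B(\cO_+,\cW,C).$$
Here we take total complexes, on which the operations act through the shuffle map. The first arrow is a homotopy equivalence, by the extra degeneracy. The second is one in each simplicial degree, so it is a quasi-isomorphism. All three terms are free over $\kk$, and their formation commutes with $\otimes_\kk\F$. The arrows therefore remain quasi-isomorphisms modulo $\eps$.

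Finally, the original identity of the color $c$ acts on $B(\cO_+,\cW,C)(c)$ as an idempotent. It induces the identity on homology, since its $4$-manifold is a product. Let $\tB(c)$ be its image. These images form the required $\cO$-algebra.
\end{proof}

\subsection{The Two Compositions}

The diagrams with one rectangle above another, and with two rectangles side by side, give products
$$\circ:\cB(w',w'')\otimes\cB(w,w')\to\cB(w,w''),\qquad *:\cB(v,v')\otimes\cB(w,w')\to\cB(vw,v'w').$$
The diagram with no inner rectangles gives a cycle $1_w\in\cB(w,w)$. Both products are associative, the $1_w$ are units for $\circ$, and
\begin{equation}\label{eq:interchange}
1_v*1_w=1_{vw},\qquad(x'*y')\circ(x*y)=(x'\circ x)*(y'\circ y).
\end{equation}
Indeed, the two sides of each identity come from the same operation. The words from $\Sigma$ to $\Sigma'$ are thus the objects of a dg category $\cB_{\Sigma,\Sigma'}$, and concatenation is a dg functor. The same is true for $\tB$. We write
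$$H(w,w')=H_*\cB(w,w')=\HM(-|w|\cup|w'|;d).$$
For $Q:\Sigma\to\Sigma'$, let $Q^\vee:\Sigma'\to\Sigma$ be $Q$ with its orientation reversed. From now on, $R$ is a fixed surface of genus $d+1$.

\begin{Lemma}\label{LemmaHom}
The following hold on homology.
\begin{enumerate}
\item[(i)] A four-dimensional cobordism with corners $V$ from $|w|$ to $|w'|$ has a class $[V]\in H(w,w')$. The products $\circ$ and $*$ of such classes are the classes of the glued cobordisms, and $1_w$ is the class of $[0,1]\times|w|$. In particular, a diffeomorphism $|w|\cong|w'|$ relative to the boundary gives an isomorphism $w\cong w'$.
\item[(ii)] Under the isomorphisms $wI\cong w\cong Iw$, we have $x*1_I=x=1_I*x$ for every class $x$.
\item[(iii)] For $Q:R\to\Sigma$ there is a class $\eta\in H(I_R,QQ^\vee)$ such that the maps
\begin{align*}
H(Q,u)&\to H(I_R,uQ^\vee),& x&\mapsto(x*1)\circ\eta,\\
H(Q^\vee v,w)&\to H(v,Qw),& x&\mapsto(1*x)\circ(\eta*1)
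\end{align*}
are isomorphisms for all $u:R\to\Sigma$, $v:R\to\Sigma'$ and $w:\Sigma\to\Sigma'$.
\item[(iv)] If $v,v':\Sigma\to R$ and $w,w':R\to\Sigma'$, then $*:H(v,v')\otimes H(w,w')\to H(vw,v'w')$ is an isomorphism. If $v,w:R\to R$, then $\circ:H(I_R,w)\otimes H(v,I_R)\to H(v,w)$ is an isomorphism.
\end{enumerate}
\end{Lemma}

\begin{proof}
Filling the inner boundaries of $X(S)$ with the given cobordisms produces their union, with collars inserted. So (i) follows from (F1). In (ii), the operators in question are induced by product cobordisms.

For (iii), apply the construction of $X(S)$ to a rectangle with one band, labeled $Q$ and shaped like a cup. This gives a $4$-manifold bounding $-I_R\cup QQ^\vee$, and we let $\eta$ be its class. A cap gives $\zeta\in H(Q^\vee Q,I_\Sigma)$ in the same way. Each of $(1*\zeta)\circ(\eta*1)$ and $(\zeta*1)\circ(1*\eta)$ is the class of a $4$-manifold built from a single zigzag band. Straightening the band shows that both are identities. Thus $\eta$ and $\zeta$ are the unit and counit of an adjunction. By (\ref{eq:interchange}) and (ii), the inverses of the two maps are $y\mapsto(1*\zeta)\circ(y*1)$ and $y\mapsto(\zeta*1)\circ(1*y)$.

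For (iv), the region between two rectangles placed side by side is an octagon labeled $R$, and $X(S)$ is the cobordism of (F3). In the second case, the band labeled $I_R$ merges with the two regions next to it to form such an octagon, and (F3) applies again.
\end{proof}

We regard words as representable modules in the derived category of $\cB_{\Sigma,\Sigma'}$, so that morphisms have cones; see \cite{Ke} for this formalism. In our ungraded setting the shift functor is the identity. For a set of objects $\cS$, let $\langle\cS\rangle$ be the smallest full subcategory that contains $\cS$ and is closed under isomorphisms, cones and summands. Since dg functors extend to exact functors,
\begin{equation}\label{eq:ideal}
w\in\langle\cS\rangle\quad\Longrightarrow\quad uw\in\langle u\cS\rangle\ \text{ and }\ wv\in\langle\cS v\rangle.
\end{equation}

\section{The Surgery Triangle}

Let $a_0,a_1,a_2$ be simple closed curves on a torus $T^2$, any two of which meet once, with indices taken mod $3$. Let $H_i$ be the solid torus with boundary $T^2$ and meridian $a_i$. For $i\neq j$, the sphere $-H_i\cup H_j$ bounds a ball $B_{ij}$. As a cobordism from $H_i$ to $H_j$, this ball is a $2$-handle attached along the core of $H_i$. Hence $B_{ij}\cup_{H_j}B_{jk}$ is a ball with a $2$-handle attached along an unknot, and the belt circle is the core of $H_k$. The framing is $0$ if $k=i$, and $\pm1$ otherwise. We call the curves a \emph{triad} if the framing is $-1$ whenever $(j,k)=(i+1,i+2)$. This is the convention of \cite[\S2.3]{KMOS}. Given $a_0$ and $a_2$, one of the two curves $a_2\pm a_0$ completes them to a triad.

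Fix a triad and a surface $\Sigma$. Form the boundary connected sums
$$N_i=I_\Sigma\,\natural\,H_i:\Sigma\to\Sigma\#T^2,$$
and let $x_{ij}\in H(N_i,N_j)$ be the class of $(D^2\times\Sigma)\,\natural\,B_{ij}$. In this section we omit the symbol $\circ$.

\begin{Proposition}\label{PropTriangle}
The cone of $x_{01}:N_0\to N_1$ is isomorphic to $N_2$.
\end{Proposition}

\begin{proof}
\emph{Step 1: products on homology.} Let $\Lambda=H(I_\Sigma,I_\Sigma)=\HM(S^1\times\Sigma;d)$, acting on the groups $H(N_i,N_j)$ by $\lambda x=\lambda*x$. By (\ref{eq:interchange}) and Lemma \ref{LemmaHom}(ii), $\Lambda$ is a commutative ring and composition is $\Lambda$-bilinear. If $x$ is the class of $(D^2\times\Sigma)\,\natural\,V$, then $\lambda\mapsto\lambda x$ is induced by the cobordism $([0,1]\times S^1\times\Sigma)\,\natural\,V$. Taking $V$ to be a ball, we see that $H(N_i,N_j)$ is a free $\Lambda$-module with basis $x_{ij}$ for $i\neq j$.

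Let $b_m\in\Lambda$ be the class of $(D^2\times\Sigma)\#\CPbar$ in the $\spinc$ structure with $c_1=2m+1$ on the exceptional sphere. By (F4), multiplication by $b_m$ is $U^{m(m+1)/2}$. So $b_m=b_{-m-1}$, almost all the $b_m$ vanish, and
$$\upsilon=\sum_{m\geq0}b_m$$
is a unit of $\Lambda$. By the definition of a triad,
\begin{equation}\label{eq:zero}
x_{i+1,i+2}\,x_{i,i+1}=\sum_{m\in\Z}b_m\,x_{i,i+2}=0.
\end{equation}

Let $E=H(N_0,N_0)$ and $\theta=x_{10}x_{01}\in E$. We claim that $E$ is a free $\Lambda$-module with basis $1,\theta$. The map $\lambda\mapsto\lambda\theta$ is induced by a $2$-handle attached along a $0$-framed unknot. A $3$-handle cancels it, so this map is injective. If $\lambda_0+\lambda_1\theta=0$, then composing on the right with $x_{20}$ and using (\ref{eq:zero}) gives $\lambda_0x_{20}=0$. Thus $\lambda_0=0$, and then $\lambda_1=0$. Since $-N_0\cup N_0=(S^1\times\Sigma)\#(S^1\times S^2)$, we have $\dim E\leq2\dim\Lambda$ by (F5). This proves the claim. In particular $E$ is commutative.

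\emph{Step 2: reduction to a Massey product.} Choose cycles $f_i\in\cB(N_i,N_{i+1})$ representing $x_{i,i+1}$. By (\ref{eq:zero}) there are chains $h_i$ with $\partial h_i=f_{i+1}f_i$. Put
$$\psi_i=[f_{i+2}h_i+h_{i+1}f_i]\in H(N_i,N_i).$$
The triangle detection lemma \cite[Lemma 4.2]{OS4} concerns chain maps $f_i$ and homotopies $h_i$ satisfying these equations. It states that if all the $\psi_i$ are isomorphisms, then $(h_0,f_1)$ is a quasi-isomorphism from the cone of $f_0$ to the third complex. We apply it to the complexes $\cB(w,N_i)$ for every $w$. It then suffices to show that each $\psi_i$ is invertible. By cyclic symmetry we need only treat $\psi=\psi_0\in E$.

\emph{Step 3: a first order deformation.} Let $N'$ be $N_0$ marked by the core $\gamma$ of $H_0$. Markings do not affect the groups $H(w,w')$, so the product cobordism gives an isomorphism $j\in H(N_0,N')$. The exact sequences
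$$0\to\cB\xrightarrow{\ \eps\ }\tB\to\cB\to0$$
have connecting maps $\beta:H(w,w')\to H(w,w')$, which satisfy $\beta(xy)=\beta(x)y+x\beta(y)$.

Between unmarked objects all weights are $1$. The homology of $\tB$ is then $H\otimes\kk$, and $\beta=0$. The same holds for the colors $(N_1,N')$ and $(N_2,N')$. Indeed, for $i=1,2$ the curve $\gamma$ bounds a disk $D_i$ in the summand $-H_i\cup H_0$. After rescaling the generators by powers of $t$, we may take $\rho$ to be $\frac{i}{4\pi}\int_{D_i}F_{A^t}$ plus a constant, and then all weights in the differential are $1$.

Define $\delta\in E$ by $\beta(j)=j\delta$. Then $\beta(jx)=j\delta x$ for all $x\in H(N_i,N_0)$. Since $\beta$ vanishes on $H(N_1,N')$, we get $\delta x_{10}=0$, and hence
\begin{equation}\label{eq:dtheta}
\delta\theta=0.
\end{equation}

Next consider the weighted composition $N_1\to N_2\to N'$. With the above choice of $\rho$, the exponent (\ref{eq:weight}) is, up to an additive constant, half the value of $c_1$ on the closed surface $\nu\cup D_1\cup D_2$. Fill the two inputs with the $4$-manifolds defining $x_{12}$ and $x_{20}$. Then $\nu\cup D_2$ is the cocore of the $(-1)$-framed $2$-handle in $B_{12}\cup B_{20}$. The closed surface meets the exceptional sphere once, so it represents the exceptional class up to sign. Therefore, for some integer $a$,
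\begin{equation}\label{eq:twisted}
(jx_{20}\otimes1)(x_{12}\otimes1)=\sum_{m\in\Z}j\,b_mx_{10}\otimes t^{m+a}=j\,\upsilon x_{10}\otimes\eps.
\end{equation}
The second equality holds because $m$ and $-m-1$ have opposite parity.

Let $\tilde f_0$, $\tilde f_1$ and $\tilde g$ be cycles of $\tB$ representing $x_{01}\otimes1$, $x_{12}\otimes1$ and $jx_{20}\otimes1$. Write $j$ also for a cycle representing $j$. After adding boundaries, we may assume that the three cycles reduce to $f_0$, $f_1$ and $jf_2$ modulo $\eps$. Let $\tilde h_0$ and $\tilde h_1$ be any lifts of $h_0$ and $jh_1$. Then
$$\tilde f_1\tilde f_0+\partial\tilde h_0=\eps y_0,\qquad\tilde g\tilde f_1+\partial\tilde h_1=\eps y_1$$
for cycles $y_0\in\cB(N_0,N_2)$ and $y_1\in\cB(N_1,N')$. For these two colors, multiplication by $\eps$ is the injection $H\to H\otimes\kk$. So (\ref{eq:zero}) gives $[y_0]=0$, and (\ref{eq:twisted}) gives $[y_1]=j\upsilon x_{10}$. The chain $\tilde g\tilde h_0+\tilde h_1\tilde f_0$ lifts a representative of $j\psi$, and
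$$\partial(\tilde g\tilde h_0+\tilde h_1\tilde f_0)=\eps\,(jf_2y_0+y_1f_0).$$
Thus $\beta(j\psi)=j\upsilon\theta$, which is to say
\begin{equation}\label{eq:dpsi}
\delta\psi=\upsilon\theta.
\end{equation}

\emph{Step 4: conclusion.} Since $E$ is commutative, (\ref{eq:dtheta}) and (\ref{eq:dpsi}) give $\upsilon\theta^2=\psi\delta\theta=0$, so $\theta^2=0$. Write $\delta=\lambda_0+\lambda_1\theta$ and $\psi=\mu_0+\mu_1\theta$. Equation (\ref{eq:dtheta}) says that $\lambda_0=0$, and then (\ref{eq:dpsi}) says that $\lambda_1\mu_0=\upsilon$. Hence $\mu_0$ is a unit, and so is $\psi$.
\end{proof}

From here on all cobordisms are unmarked. Write $T_\phi:\Sigma\to\Sigma$ for the mapping cylinder of $\phi$. For a nonseparating curve $\alpha\subset\Sigma$, let $\tau_\alpha$ be the Dehn twist, let $\Sigma_\alpha$ be the result of surgery on $\alpha$, and let $L_\alpha:\Sigma_\alpha\to\Sigma$ be the corresponding one-handle cobordism.

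\begin{Corollary}\label{CorTwist}
There is a sign $\sigma$, independent of $\alpha$, and a morphism $I_\Sigma\to T_{\tau_\alpha^\sigma}$ whose cone is isomorphic to $L_\alpha^\vee L_\alpha$.
\end{Corollary}

\begin{proof}
Consider the knot $K=\{\frac12\}\times\alpha$ in $I_\Sigma$. Let $a_0$ be its meridian and $a_2$ the longitude given by the surface, and complete these to a triad. Filling the exterior of $K$ along $a_0$ gives $I_\Sigma$, and filling along $a_2$ gives $L_\alpha^\vee L_\alpha$. Filling along $a_1=a_2\pm a_0$ gives the mapping cylinder of $\tau_\alpha^{\sigma}$ for a sign $\sigma$. This sign is independent of $\alpha$, because any two nonseparating curves are related by an orientation-preserving diffeomorphism.

Join $K$ to the incoming boundary by an arc. A regular neighborhood of that boundary, the arc and $K$ is a copy of $N_0$. Its complement is a cobordism $W:\Sigma\#T^2\to\Sigma$, and the three fillings are the $N_iW$. Now apply the dg functor $w\mapsto wW$ to Proposition \ref{PropTriangle}.
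\end{proof}

\section{Resolving the Diagonal}

\begin{Lemma}\label{LemmaVanish}
If $\Sigma$ has genus $g>d+1$, there is an orientation-preserving diffeomorphism $\phi$ of $\Sigma$ with $H(I_\Sigma,T_\phi)=0$.
\end{Lemma}

\begin{proof}
Let $G$ be a surface of genus two, and let $p:G\to S^1$ be a smooth map which is onto on fundamental groups. The map
$$S^1\times G\to S^1,\qquad(z,x)\mapsto z^{g-1}p(x)$$
is a fibration. Its fiber is a connected $(g-1)$-fold cover of $G$, so it has genus $g$. We identify the fiber with $\Sigma$ and choose $\phi$ so that $-I_\Sigma\cup T_\phi$ is this fibered manifold. The homology class of the fiber is $(g-1)[G]$ plus the class of the tori $S^1\times p^{-1}(\text{point})$, suitably oriented.

Suppose that $\s$ has degree $d$ and $\HM(S^1\times G,\s)\neq0$. By (F2), $c_1(\s)$ vanishes on these tori, and the even number $\langle c_1(\s),G\rangle$ is $0$ or $\pm2$. So $d$ is $0$ or $\pm(g-1)$. This contradicts $0<d<g-1$.
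\end{proof}

A \emph{compression body} $Q:R\to\Sigma$ is a cobordism obtained by attaching one-handles to $I_R$, with any identification of the outgoing boundary with $\Sigma$. If $\Sigma$ has genus $g$, there are $g-1-d$ handles.

\begin{Proposition}\label{PropDiagonal}
For every surface $\Sigma$ of genus $g\geq d+1$, there is a finite set $\cQ(\Sigma)$ of compression bodies $R\to\Sigma$ such that
$$I_\Sigma\in\big\langle\,Q_1^\vee Q_2\ :\ Q_1,Q_2\in\cQ(\Sigma)\,\big\rangle.$$
\end{Proposition}

\begin{proof}
We use induction on $g$. If $g=d+1$, we take the mapping cylinder of one diffeomorphism $R\to\Sigma$. In particular we take $\cQ(R)=\{I_R\}$.

Let $g>d+1$ and let $\phi$ be as in Lemma \ref{LemmaVanish}. Dehn twists about nonseparating curves generate the mapping class group. Since $\Sigma$ is closed, they satisfy the chain relation $(\tau_1\cdots\tau_{2g})^{4g+2}=1$ (see \cite{FM}). This relation and its conjugates express the inverse of each such twist as a product of such twists. Hence, for the sign $\sigma$ of Corollary \ref{CorTwist}, there are nonseparating curves $\alpha_1,\dots,\alpha_m$ with
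$$T_\phi\cong T_1\cdots T_m,\qquad T_i=T_{\tau_{\alpha_i}^\sigma}.$$
Concatenating the morphism $I_\Sigma\to T_i$ with $T_1\cdots T_{i-1}$ on the left, we obtain a sequence
\begin{equation}\label{eq:chain}
I_\Sigma\to T_1\to T_1T_2\to\dots\to T_1\cdots T_m\cong T_\phi.
\end{equation}
The cone of the $i$th arrow is $T_1\cdots T_{i-1}L_{\alpha_i}^\vee L_{\alpha_i}$. It has the form $K_i^\vee L_i$, where $K_i$ and $L_i$ are one-handle cobordisms from a surface $\Sigma_i$ of genus $g-1$ to $\Sigma$. By the octahedral axiom, the cone of the composite (\ref{eq:chain}) lies in $\langle K_i^\vee L_i:1\leq i\leq m\rangle$. But the composite is zero by Lemma \ref{LemmaVanish}, so its cone is $I_\Sigma\oplus T_\phi$. We conclude that
$$I_\Sigma\in\langle K_i^\vee L_i:1\leq i\leq m\rangle.$$
By the inductive hypothesis and (\ref{eq:ideal}),
$$K_i^\vee L_i\cong K_i^\vee I_{\Sigma_i}L_i\in\big\langle\,(Q_1K_i)^\vee(Q_2L_i)\ :\ Q_1,Q_2\in\cQ(\Sigma_i)\,\big\rangle.$$
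So we may take $\cQ(\Sigma)$ to consist of the compression bodies $|QK_i|$ and $|QL_i|$, for $1\leq i\leq m$ and $Q\in\cQ(\Sigma_i)$.
\end{proof}

\begin{Theorem}\label{ThmGen}
Let $\Sigma$ and $\Sigma'$ have genus greater than $d$. Every word $w:\Sigma\to\Sigma'$ lies in
$$\big\langle\,Q^\vee Q'\ :\ Q\in\cQ(\Sigma),\ Q'\in\cQ(\Sigma')\,\big\rangle.$$
In particular, every word $R\to\Sigma'$ lies in $\langle\cQ(\Sigma')\rangle$.
\end{Theorem}

\begin{proof}
First let $u:R\to R$. A basis of the finite dimensional space $H(I_R,u)$ gives a morphism to $u$ from a finite sum of copies of $I_R$. By Lemma \ref{LemmaHom}(iv), this morphism induces an isomorphism on $H(v,-)$ for every $v$. It is therefore an isomorphism, and $u\in\langle I_R\rangle$.

In general $w\cong I_\Sigma wI_{\Sigma'}$. By Proposition \ref{PropDiagonal} and (\ref{eq:ideal}), $w$ lies in the subcategory generated by the words
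$$Q_1^\vee\,\big(Q_2\,w\,(Q_1')^\vee\big)\,Q_2',\qquad Q_1,Q_2\in\cQ(\Sigma),\quad Q_1',Q_2'\in\cQ(\Sigma').$$
The middle factor goes from $R$ to $R$, so each of these words lies in $\langle Q_1^\vee Q_2'\rangle$.
\end{proof}

\section{Proof of Theorem \ref{ThmOne}}

For a surface $\Sigma$ and a word $w:\Sigma\to\Sigma'$, define
$$A(\Sigma)=\bigoplus_{Q_1,Q_2\in\cQ(\Sigma)}\cB(Q_1,Q_2),\qquad M(w)=\bigoplus_{Q\in\cQ(\Sigma),\ Q'\in\cQ(\Sigma')}\cB(Q',Qw).$$
The product in $A(\Sigma)$ is $\circ$. Elements $a\in A(\Sigma)$ and $a'\in A(\Sigma')$ act on $M(w)$ by
$$a\cdot x\cdot a'=(a*1_w)\circ x\circ a'.$$
An element $y\in\cB(w,w')$ gives the map $x\mapsto(1*y)\circ x$ from $M(w)$ to $M(w')$. By (\ref{eq:interchange}) this is a map of bimodules, so $M$ is a dg functor from $\cB_{\Sigma,\Sigma'}$ to bimodules. The homology of $A(\Sigma)$ and of $M(w)$ is a finite sum of Floer groups, and is finite dimensional.

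\medskip\noindent\emph{Proof of} (ii). Fix $w':\Sigma'\to\Sigma''$. For $z:R\to\Sigma'$, let $h(z)$ be the right $A(\Sigma')$-module $\bigoplus_{Q'}\cB(Q',z)$, and define $h(zw')$ likewise. The formula $x\otimes y\mapsto(x*1_{w'})\circ y$ is balanced over $A(\Sigma')$. Computing the derived tensor product with the bar complex, we obtain a map
\begin{equation}\label{eq:mult}
h(z)\Lotimes_{A(\Sigma')}M(w')\to h(zw'),
\end{equation}
which is a natural transformation of dg functors of $z$ and $w'$. If $z\in\cQ(\Sigma')$, then $h(z)=1_z\cdot A(\Sigma')$, and (\ref{eq:mult}) is a quasi-isomorphism. This property passes to cones and summands, so it holds for all $z$ by Theorem \ref{ThmGen}. Taking $z=Qw$ and summing over $Q\in\cQ(\Sigma)$ gives a quasi-isomorphism of bimodules
\begin{equation}\label{eq:tensor}
M(w)\Lotimes_{A(\Sigma')}M(w')\to M(ww'),
\end{equation}
natural in $w$ and $w'$.

\medskip\noindent\emph{Proof of} (\ref{eq:Ext}) \emph{and of perfectness.} We show that
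\begin{equation}\label{eq:ff}
M:H(w_0,w_1)\to\Ext\big(M(w_0),M(w_1)\big)
\end{equation}
is an isomorphism and that $M(w_0)$ is perfect. For fixed $w_1$, both properties pass to cones and summands in the variable $w_0$. By Theorem \ref{ThmGen} we may assume that $w_0=Q_0^\vee Q_0'$, with $Q_0\in\cQ(\Sigma)$ and $Q_0'\in\cQ(\Sigma')$.

Let $e\in\cB(Q_0',Q_0w_0)$ be a cycle representing $\eta*1_{Q_0'}$. It defines a map of bimodules $P\to M(w_0)$, $x\otimes y\mapsto x\cdot e\cdot y$, where
$$P=\bigoplus_{Q,Q'}\cB(Q_0,Q)\otimes\cB(Q',Q_0')$$
is a summand of the free bimodule $A(\Sigma)\otimes A(\Sigma')$. By (\ref{eq:interchange}) and Lemma \ref{LemmaHom}(ii), the induced map on homology is $x\otimes y\mapsto\big((x*1)\circ\eta\big)*y$. This is the composite
$$H(Q_0,Q)\otimes H(Q',Q_0')\to H(I_R,QQ_0^\vee)\otimes H(Q',Q_0')\xrightarrow{\ *\ }H(Q',QQ_0^\vee Q_0').$$
The two arrows are isomorphisms, by parts (iii) and (iv) of Lemma \ref{LemmaHom}. So $M(w_0)\simeq P$ is perfect, and evaluation at $e$ identifies $\Ext(M(w_0),M(w_1))$ with $H(Q_0',Q_0w_1)$. Under this identification (\ref{eq:ff}) becomes $x\mapsto(1*x)\circ(\eta*1)$, which is an isomorphism by Lemma \ref{LemmaHom}(iii).

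\medskip\noindent\emph{Proof of} (i). Write $A=A(\Sigma)$ and $D=M(I_\Sigma)$. The isomorphisms $Q\cong QI_\Sigma$ show that $D\simeq A$ as a right module. For a right module $N$, consider the natural map
$$N\to\RHom_A(D,N\Lotimes_AD).$$
For $N=A$ it is $a\mapsto a*1_I$, which is a quasi-isomorphism by Lemma \ref{LemmaHom}(ii). It is therefore also a quasi-isomorphism for $N=D$. In both cases it is a map of bimodules, by naturality. Since $I_\Sigma I_\Sigma\cong I_\Sigma$, we have $D\Lotimes_AD\simeq D$ by (\ref{eq:tensor}). Hence, as bimodules,
$$A\simeq\RHom_A(D,D)\simeq\RHom_A(D,D\Lotimes_AD)\simeq D.$$
As $D$ is perfect, $A$ is smooth. Formula (\ref{eq:trace}) is now the case $W_0=I_\Sigma$ of (\ref{eq:Ext}), and this completes (iii).

\medskip\noindent\emph{Proof of} (iv). This follows from Lemma \ref{LemmaHom}(i), the functoriality of $M$, and the naturality of (\ref{eq:tensor}). \qed

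\begin{Remark}
Up to Morita equivalence the theory does not depend on our choices. By Theorem \ref{ThmGen}, the category of perfect $A(\Sigma)$-modules is the one generated by all words $R\to\Sigma$, whatever the set $\cQ(\Sigma)$. Given two sets of choices in Section 3, repeat the construction with two copies of every cobordism. Use the first set for colors and trees involving only first copies, use the second set for those involving only second copies, and extend to the rest by the same induction. Both original theories map to the new one, compatibly with $\circ$ and $*$. These maps are quasi-isomorphisms on morphism complexes, and are essentially surjective by Lemma \ref{LemmaHom}(i).
\end{Remark}

We record two consequences. For a $\spinc$ structure $\s_0$ of degree $d$ on $W$, let $e_{\s_0}\in H(W,W)$ be the class of $[0,1]\times W$ in the pulled back $\spinc$ structure. By (F1), composition with $e_{\s_0}$ projects onto the $\spinc$ structures that restrict to $\s_0$ on $W$. The $e_{\s_0}$ are thus orthogonal idempotents with sum $1_W$, almost all of them zero. They split $M(W)$ into perfect summands $M(W,\s_0)$, and (\ref{eq:ff}) gives the following counterpart of (\ref{eq:Ng}).

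\begin{Corollary}\label{CorSpinc}
For $\spinc$ structures $\s_i$ of degree $d$ on cobordisms $W_i:\Sigma\to\Sigma'$,
$$\bigoplus_{\s|_{W_0}=\s_0,\ \s|_{W_1}=\s_1}\HM(-W_0\cup W_1,\s)\cong\Ext\big(M(W_0,\s_0),M(W_1,\s_1)\big).$$
\end{Corollary}

The second consequence makes no mention of dg algebras. Put
$$\|W\|=\sum_{Q\in\cQ(\Sigma),\ Q'\in\cQ(\Sigma')}\dim\HM(-Q'\cup QW;d).$$
Each term is an extremal Floer group, in which the adjunction inequality for $R$ is an equality.

\begin{Corollary}
For each surface $\Sigma$ of genus greater than $d$ there is a constant $r$ with the following properties. If $Y$ is obtained by identifying the ends of $W:\Sigma\to\Sigma$, then $\dim\HM(Y;d)\leq r\|W\|$. If $W$ and $W'$ are composable along $\Sigma$, then $\|WW'\|\leq r\|W\|\,\|W'\|$.
\end{Corollary}

\begin{proof}
We have $\|W\|=\dim H_*M(W)$. The bimodule $A=A(\Sigma)$ is a summand of an iterated cone of some number $r$ of copies of $A\otimes A$. Apply the exact functors $\RHom(-,M(W))$ and $M(W)\Lotimes_A(-)\Lotimes_AM(W')$ to this description.
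\end{proof}

\section{Proof of Theorem \ref{ThmTwo}}

We take $d=1$, and remove the reducibles by forming a connected sum with a suitable fibered manifold. Let $Z_n$ be the result of $0$-surgery on the right-handed $(2,4n+1)$ torus knot. It fibers over the circle, with fiber $F_n$ of genus $2n$. Write $Z_n=-I_{F_n}\cup T_{\phi_n}$, and let $\mathfrak t$ be the unique $\spinc$ structure on $Z_n$ of degree $1$.

\begin{Lemma}\label{LemmaProbe}
For every closed connected oriented $\spinc$ $3$-manifold $(Y,\s)$, there is an isomorphism of vector spaces $\HM(Y\#Z_n,\s\#\mathfrak t)\cong\HM^{(n)}(Y,\s)$.
\end{Lemma}

\begin{proof}
By \cite{KLT}, the $\F[[U]]$-module $\widehat{\HM}_\bullet$ is isomorphic to the completion of $\HF^-$, so we may compute in Heegaard Floer homology. For $0$-surgery on a positive torus knot with symmetrized Alexander polynomial $\sum a_jx^j$, the group $\HF^+$ in degree $1$ is $\F[U]/U^{t_1}$, where $t_1=\sum_{j\geq1}ja_{1+j}$ \cite[Theorem 7.2 and \S8.1]{OS1}. Here $a_j=(-1)^j$ for $|j|\leq2n$, so
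$$t_1=1-2+3-\dots+(2n-1)=n.$$
Since $\mathfrak t$ is not torsion, $\HF^+(Z_n,\mathfrak t)$ agrees with the completed $\HF^-(Z_n,\mathfrak t)$. The completed complex of $(Z_n,\mathfrak t)$ is therefore homotopy equivalent to the cone of $U^n$ on $\F[[U]]$. The complex of a connected sum is the tensor product over $\F[[U]]$ of the complexes of the summands \cite[Theorem 6.2]{OS2}. So the complex of $(Y\#Z_n,\s\#\mathfrak t)$ is equivalent to the cone of $U^n$ on that of $(Y,\s)$.
\end{proof}

For a compact connected oriented $3$-manifold $Y$ with boundary $\Sigma$, form the cobordism
$$Y^+=I_{F_n}\,\natural\,Y:F_n\to F_n\#\Sigma.$$
A $\spinc$ structure $\s$ on $Y$ has a unique extension $\s^+$ of degree $1$ to $Y^+$. Define
$$A_n(\Sigma)=A(F_n)^{\mathrm{op}}\otimes A(F_n\#\Sigma),\qquad M_n(Y,\s)=M(Y^+,\s^+),\qquad\Theta=M(T_{\phi_n})\Lotimes_{A(F_n)}(-).$$
By Theorem \ref{ThmOne}, the algebra is smooth and proper, the module is perfect, and $\Theta$ has an inverse given by $\phi_n^{-1}$. Moreover $\Theta M_n(Y,\s)\simeq M(T_{\phi_n}Y^+,\s^+)$, by the naturality of (\ref{eq:tensor}).

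In $-Y_0^+\cup T_{\phi_n}Y_1^+$, the two disks along which the boundary sums were formed fit together into a separating sphere. This sphere exhibits the manifold as
$$-Y_0^+\cup T_{\phi_n}Y_1^+=(-Y_0\cup_\Sigma Y_1)\,\#\,Z_n.$$
The $\spinc$ structures on it that restrict to $\s_0^+$ and $\s_1^+$ are exactly the $\s\#\mathfrak t$ with $\s|_{Y_0}=\s_0$ and $\s|_{Y_1}=\s_1$. Theorem \ref{ThmTwo} now follows from Corollary \ref{CorSpinc} and Lemma \ref{LemmaProbe}. \qed

\begin{Remark}
The remaining degrees on a nonseparating surface $\Sigma\subset Y$ are also covered. Negative degrees reduce to positive ones on reversing the orientation of $\Sigma$. Suppose that $\s_0$ has degree zero on the manifold $W$ obtained by cutting $Y$ along $\Sigma$. Cutting $Y\#Z_n$ along $\Sigma\#F_n$ gives a cobordism $W_n$, which is the union of $W$ and $T_{\phi_n}$ along two disks. The structures $\s_0$ and $\mathfrak t$ determine a $\spinc$ structure $\s_0'$ of degree $1$ on $W_n$. Corollary \ref{CorSpinc} and Lemma \ref{LemmaProbe} then give
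$$\bigoplus_{\s|_W=\s_0}\HM^{(n)}(Y,\s)\cong\HH^*\big(A(\Sigma\#F_n),M(W_n,\s_0')\big).$$
\end{Remark}

\end{document}
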